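# Mass, capacity and isoperimetry in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp isoperimetric comparison theorem for asymptotically flat manifolds with nonnegative scalar curvature, in every dimension $n\ge3$ and with no restriction on the compact topology. Beyond the area of the Schwarzschild horizon, the largest volume enclosed by a given area grows no faster than in the Schwarzschild manifold of the same mass. It follows that the Hawking mass of an isoperimetric region is at most the ADM mass, and that Huisken's isoperimetric mass and the isocapacitary masses equal the ADM mass. It also follows that the ADM mass is lower semicontinuous under $C^0$ convergence, and that non-flat domains have positive Bartnik mass. These results were previously known in dimension three. The proof uses the mass–capacity inequality and symmetrization. It also gives a short proof of the full Riemannian Penrose inequality that uses no flow.

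## 1. Introduction

### 1.1 Setting

Let $n\ge 3$ and $\omega=|S^{n-1}|$. We call a smooth, connected, orientable, complete manifold $(M^n,g)$ *admissible* if:

- it has one end, on which $g=\delta+O_2(|x|^{-\tau})$ with $\tau>(n-2)/2$;
- its scalar curvature is nonnegative and integrable;
- $\partial M$ is empty, or compact and minimal.

The boundary need not be connected or outermost. We write $m$ for the ADM mass.

A *region* is a set $E\subset M$ of finite volume $|E|$ and finite perimeter. Regions are understood to enclose $\partial M$. Thus $P(E)$ is the perimeter of $E$ in $\operatorname{int}M$ plus the area of the part of $\partial M$ not covered by $E$. Equivalently, attach a collar behind $\partial M$ and add it to $E$. Put
$$a_*=\inf_E P(E),\qquad W(a)=\sup\{|E|:P(E)\le a\}.$$

For $a\geq 0$ let $r(a)=(a/\omega)^{1/(n-1)}$. In the Schwarzschild manifold of mass $\mu\ge0$, the horizon has area $a_\mu=\omega(2\mu)^{\frac{n-1}{n-2}}$. The symmetric sphere of area $a\ge a_\mu$ has mean curvature and enclosed volume
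$$h_\mu(a)=\frac{n-1}{r(a)}\sqrt{1-2\mu\, r(a)^{2-n}},\qquad V_\mu(a)=\int_{a_\mu}^a\frac{ds}{h_\mu(s)} .$$
With $r=r(a)$ we have $V_0(a)=\omega r^n/n$. As $a\to\infty$,
$$V_\mu(a)=V_0(a)+\tfrac12(\mu+o(1))\,\omega r^2,\qquad V_\mu(a+C)=V_\mu(a)+O(r). \tag{1.1}$$

### 1.2 Previous results

In dimension three, mass, area and capacity are related by monotonicity formulas. Huisken and Ilmanen [HI] proved that the Hawking mass of a connected outer-minimizing surface is at most $m$. Bray and Miao [BMi] used their flow to bound capacity by area. Oronzio [Or] and Miao [Mi] obtained sharp inequalities of this kind from harmonic functions, following [AMO]. All these arguments apply the Gauss–Bonnet theorem to connected level sets. Their main consequences have therefore been confined to $n=3$.

- **Isoperimetric mass.** Huisken [Hu] proposed a mass defined by area and volume alone. For $n=3$ it equals $m$ [FST, JL, CESY]. For $n\ge4$ this was known for metrics asymptotic to Schwarzschild [EM]. In general only the lower bound given by coordinate balls was known; see [GH].
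- **Isocapacitary masses.** These were introduced in [J2, BFM]. They equal $m$ for $n=3$; see [BFM, Be].
- **Semicontinuity.** The mass is lower semicontinuous under pointed $C^0$ convergence for $n=3$ [JL], and under pointed $C^2$ convergence for $n\le7$ [J1].
- **Bartnik mass.** It is positive on non-flat domains for $n=3$ [HI].

The Riemannian Penrose inequality $a_*\le a_m$ is known in all dimensions, by Bray's conformal flow [Br2, BL, BZ].

### 1.3 Results

**Theorem A.** *Let $(M^n,g)$ be admissible. Then $a_*\le a_m$, and $W-V_m$ is nonincreasing on $[a_m,\infty)$. In particular, every region with $P(E)\ge a_m$ satisfies*
$$|E|\le V_m(P(E))+W(a_m). \tag{1.2}$$

The theorem is sharp, since $W=V_m$ in Schwarzschild. Its first assertion is the Penrose inequality, for which only the proof is new. To our knowledge, the monotonicity and the three corollaries below are new for every $n\geq4$.

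Call a region $E$ of positive volume *isoperimetric* if $|E|=W(P(E))$. This is the usual notion whenever the isoperimetric profile is strictly increasing. The regular part of $\partial E\cap \operatorname{int}M$ has constant mean curvature $H$. It may have any number of components.

**Corollary B.** *For every isoperimetric region in an admissible manifold, with $r=r(P(E))$,*
$$m\ \ge\ \frac{r^{n-2}}2\Big(1-\frac{r^2H^2}{(n-1)^2}\Big).$$
*If $n\le7$ and equality holds with $m,H>0$, then $M\setminus E$ is isometric to the exterior of a symmetric sphere in Schwarzschild.*

Let $1<p<n$ and $\gamma=\frac{n-p}{p-1}$. For a compact set $K\supset\partial M$, let $\operatorname{Cap}_p(K)=\inf\int|\nabla u|^p$, taken over compactly supported $u$ with $u\ge1$ on $K$. Let $\rho(K)$ and $\rho_p(K)$ be the radii of the Euclidean balls with the same volume and the same $p$-capacity as $K$. Taking suprema over exhaustions $(K_j)$ by compact regions, define
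$$m_{\rm iso}=\sup\limsup_{j\to\infty}\frac{2\big(|K_j|-V_0(P(K_j))\big)}{\omega\, r(P(K_j))^2},$$
$$m_p=\sup\limsup_{j\to\infty}\frac{2(\gamma+n-2)}{\gamma+n}\,\rho(K_j)^{n-3}\big(\rho(K_j)-\rho_p(K_j)\big).$$
For $n=3$, $m_{\rm iso}$ is Huisken's mass and $m_2$ is Jauregui's capacity–volume mass.

**Corollary C.** *Every admissible manifold satisfies $m_{\rm iso}=m_p=m$ for all $1<p<n$.*

Call an admissible manifold *horizon-free* if its interior contains no compact minimal hypersurface. For $n\ge8$ this includes hypersurfaces with a singular set of dimension at most $n-8$. An $n$-manifold $X$ with a continuous metric $\bar g$ is a *local limit* of $(M_i,g_i)$ if there are open sets $X_i$ exhausting $X$, and embeddings $X_i\to\operatorname{int}M_i$, along which $g_i\to\bar g$ locally uniformly.

**Corollary D.**

1. *Let $(X,\bar g)$ have one end, with $\bar g$ continuous and $\bar g\to\delta$ at infinity. If this end is a local limit of horizon-free manifolds with masses $m_i$, then $m_{\rm iso}(X,\bar g)\le\liminf m_i$. If $X$ is admissible, its ADM mass obeys the same bound.*
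2. *A connected, non-flat Riemannian $n$-manifold has positive Bartnik mass. That is, the horizon-free $n$-manifolds into whose interior it embeds isometrically have masses bounded away from zero.*

We do not prove the Hawking mass bound for arbitrary outer-minimizing hypersurfaces.

### 1.4 The idea

For a connected horizon in dimension three, [Br2, BMi, Or] bound the capacity from above by both $m$ and $\sqrt{|\partial M|/16\pi}$. These two bounds cannot be combined to compare mass with area. We instead apply the mass–capacity inequality on a hypersurface where the capacity is bounded from *below*.

If Theorem A fails, then for some $\mu>m$ the functional $|E|-V_\mu(P(E))$ has a maximizer. (This functional is used in [JL], along mean curvature flow.) The boundary of the maximizer has the mean curvature of a Schwarzschild sphere of mass $\mu$, and its exterior satisfies the Schwarzschild isoperimetric inequality. Symmetrization then bounds a Dirichlet energy and a Robin energy from below by their Schwarzschild values. The sum of these two energies is controlled by the mass. This gives $m\ge\mu$, a contradiction.

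### 1.5 Results used

Put $\kappa=(n-2)\omega$ and $c=\frac{2(n-1)}{n-2}$.

**(F1) Mass and capacity.** An admissible manifold has $m\ge0$. If $\partial M\neq\emptyset$, let $\varphi$ be harmonic with $\varphi=0$ on $\partial M$ and $\varphi\to1$ at infinity. Then $\kappa m\ge\int|\nabla\varphi|^2$. For $n\le7$, equality holds only for Schwarzschild.

This is [Br2, Theorem 9]. Its proof by reflection works whenever the positive mass theorem does; see [BL], [HM] and [BZ, §3]. That theorem is due to Schoen and Yau for $n\le7$ and to Witten for spin manifolds. For arbitrary dimension we rely on Brendle and Wang [BW].

**(F2) Isoperimetry in Schwarzschild** [Br1, BMo]. In the Schwarzschild exterior of mass $\mu>0$, every region satisfies $|E|\le V_\mu(P(E))$.

**(F3) Density** ([SY]; see also [Br2, BL]). An admissible $g$ is approximated by admissible metrics $g_j$ with $g_j/g\to1$ uniformly and $m_j\to m$, such that near infinity $g_j=U_j^{4/(n-2)}\delta$ with $U_j$ harmonic. A Neumann condition on the conformal factor keeps $\partial M$ minimal.

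**(F4) Regularity** [Ma, Si]. A region $E$ is *almost minimizing* if, for some $\Lambda$, we have $P(E)\le P(F)+\Lambda|E\triangle F|$ whenever $E\triangle F$ lies in an interior ball of radius below a fixed bound. By the density estimates such a region is bounded, and we take it to be closed. Its interior boundary is $C^1$ outside a closed singular set of dimension at most $n-8$, and the regular part is smooth where its mean curvature is constant. A boundary point touched by a ball from either side is regular, because a minimizing cone in a half-space is a hyperplane.

We also use the standard inequality $|F|^{(n-1)/n}\le C\,P(F;\operatorname{int}M)$ for sets of finite volume. It shows that $W$ is finite.

## 2. A lower bound for the mass

An *exterior domain* is an open set $D\subset M$ with bounded complement whose boundary is nonempty, lies in $\operatorname{int}M$, and has finite area. We require $D$ to be a $C^1$ domain outside a closed $\mathcal H^{n-1}$-null subset of $\partial D$.

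Let $\mathcal E(D)=\{u\in H^1_{\rm loc}(D):\nabla u\in L^2\}$. Each $u\in\mathcal E(D)$ has a trace on the regular part of $\partial D$. It also has a value $u_\infty$, defined by $u-u_\infty\in L^{2n/(n-2)}$ on the end. Put
$$\operatorname{Cap}(D)=\inf\Big\{\int_D|\nabla u|^2: u=1\text{ on }\partial D,\ u_\infty=0\Big\}.$$
The normal $\nu$ points into $D$, and $H=\operatorname{div}\nu$.

The first lemma is the conformally covariant form of (F1). Compare [HM].

**Lemma 1.** *Let $D$ be a smooth connected exterior domain in an admissible manifold. Suppose that*
$$\frac1c\int_{\partial D}Hu^2\le\int_D|\nabla u|^2+b\,u_\infty^2\qquad\text{for all }u\in\mathcal E(D). \tag{2.1}$$
*Then $\kappa m\ge\operatorname{Cap}(D)-b$.*

*Proof.* Let $Q(u)=\int_D|\nabla u|^2-c^{-1}\int_{\partial D}Hu^2$. On $\{u_\infty=0\}$ this form is a compact perturbation of the squared Dirichlet norm. On $\{u_\infty=1\}$ it is at least $-b$. By the Fredholm alternative it has a minimizer $\psi$ on $\{u_\infty=1\}$.

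Replacing $\psi$ by $|\psi|$, we may assume $\psi\ge0$. Then $\Delta\psi=0$ and $c\,\partial_\nu\psi+H\psi=0$. The maximum principle and Hopf's lemma give $\psi>0$ on $\overline D$.

Write $\Phi(u)$ for the flux at infinity of a harmonic function $u$. Integration by parts gives $\Phi(\psi)=Q(\psi)\ge-b$. Let $\varphi$ be harmonic with $\varphi|_{\partial D}=0$ and $\varphi_\infty=1$, so that $\Phi(\varphi)=\operatorname{Cap}(D)$.

The metric $\tilde g=\psi^{4/(n-2)}g$ on $\overline D$ has nonnegative scalar curvature and minimal boundary. Its mass satisfies $\kappa\tilde m=\kappa m-2\Phi(\psi)$. The function $\varphi/\psi$ is $\tilde g$-harmonic with flux $\Phi(\varphi)-\Phi(\psi)$. So (F1) gives
$$\kappa m-2\Phi(\psi)\ge\Phi(\varphi)-\Phi(\psi).$$
That is, $\kappa m\ge\operatorname{Cap}(D)+Q(\psi)$. ∎

**The model.** Fix $\mu>0$ and $A>a_\mu$. For $v\ge0$ define $I(v)$ by
$$V_\mu(I(v))=V_\mu(A)+v.$$
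Put $N(v)=\sqrt{1-2\mu\, r(I(v))^{2-n}}$, $N_0=N(0)\in(0,1)$ and $k=\kappa\mu$. Then
$$N'=\frac k{I^2},\qquad \frac{d\log I}{dN}=\frac{n-1}{n-2}\cdot\frac{2N}{1-N^2}.$$
For $N_0\le\alpha\le\frac{2N_0}{1+N_0^2}$, set
$$\Psi(v)=\frac{k\alpha}{I(v)(1-\alpha N(v))},\qquad \beta_\alpha=\Psi(0),\qquad b_\alpha=\frac{k\alpha}{1-\alpha}.$$
We have $(I\Psi)'=\Psi^2$. Hence
$$\int_0^v\Psi^2=I(v)\Psi(v)-\beta_\alpha A,\qquad \int_0^\infty\Psi^2=b_\alpha-\beta_\alpha A. \tag{2.2}$$

Since $N\geq N_0$, we have $\alpha\le\frac{2N}{1+N^2}$, which is equivalent to $\frac{\alpha}{1-\alpha N}\le\frac{2N}{1-N^2}$. So **$\Psi$ is strictly decreasing**. Finally, $\beta_\alpha$ is strictly increasing in $\alpha$, and $A(1-N_0^2)=2\mu\omega\, r(A)$ gives
$$\beta_{N_0}=\frac{h_\mu(A)}c,\qquad \frac k{1-N_0}-b_{N_0}=\kappa\mu. \tag{2.3}$$

The next lemma adapts the level-set method of Bossel and Daners [Da] to an exterior Robin problem with the opposite sign. For $F\subset D$, let $\sigma(F)\in[0,A]$ be $A$ times the fraction of $\partial D$ covered by $F$.

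**Lemma 2.** *Let $D$ be an exterior domain and $0<\theta\le1$. Suppose that every bounded $F\subset D$ satisfies*
$$P(F;D)\ge\theta\,\big(I(|F|)-A+\sigma(F)\big). \tag{2.4}$$
*Then $\operatorname{Cap}(D)\ge\theta^2k/(1-N_0)$, and for all $u\in\mathcal E(D)$,*
$$\frac{\beta_\alpha A}{|\partial D|}\int_{\partial D}u^2\le\theta^{-2}\int_D|\nabla u|^2+b_\alpha u_\infty^2 . \tag{2.5}$$

*Proof.* By cutting off on the end and truncating, it suffices to consider bounded $u$ that tend uniformly to $u_\infty$. For the capacity we may assume $0\le u\le1$. For (2.5), scaling and approximation reduce us to $u_\infty=1$, and we may then replace $u$ by $\max(|u|,1)$. In both cases $u\ge u_\infty$.

For $t>u_\infty$ put $F_t=\{u>t\}$ and $v(t)=|F_t|$. On $G=\{\nabla u\ne0\}$ put $w=v\circ u$. Since $\nabla u=0$ almost everywhere on each level set, $w$ pushes the volume of $G$ forward to a measure bounded by Lebesgue measure. So for $f\ge0$,
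$$\int_Gf(w)\le\int_0^\infty f,\qquad \int_{G\cap F_t}f(w)\le\int_0^{v(t)}f. \tag{2.6}$$

*Capacity.* Here $P(F_t;D)\ge\theta I(v(t))$ for almost every $t\in(0,1)$. Let $q=k/(1-N_0)$, so that $\int_0^\infty I^{-2}=1/q$. The coarea formula and (2.6) give
$$\theta^{-2}\int|\nabla u|^2\ge\int_G\Big(\frac{2q|\nabla u|}{\theta I(w)}-\frac{q^2}{I(w)^2}\Big)\ge2q-q=q .$$

*Proof of (2.5).* On $G$ we have
$$\theta^{-2}|\nabla u|^2\ge2\theta^{-1}\Psi(w)\,u|\nabla u|-\Psi(w)^2u^2.$$
Apply the coarea formula to the first term on the right. In the second, write $u^2=1+\int_1^u2t\,dt$ and use (2.6). With $v=v(t)$, this gives
$$\theta^{-2}\int|\nabla u|^2\ge\int_1^\infty2t\Big[\theta^{-1}\Psi(v)P(F_t;D)-\int_0^v\Psi^2\Big]dt-\int_0^\infty\Psi^2 .$$
Write $\sigma=\sigma(F_t)$. By (2.4) and (2.2), the bracket is at least
$$\beta_\alpha\sigma+\big(\beta_\alpha-\Psi(v)\big)(A-\sigma)\ \ge\ \beta_\alpha\sigma . \tag{2.7}$$
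Since $\int_1^\infty2t\,\sigma\,dt=\frac A{|\partial D|}\int_{\partial D}(u^2-1)$, inequality (2.5) follows from (2.2). ∎

Condition (2.4) forces $D$ to be connected, because a bounded component $F$ would have $P(F;D)=0$.

**Proposition 3.** *Let $M$ be admissible and $\mu>0$. Let $E$ be an almost minimizing region with $A=P(E)>a_\mu$. Suppose that its regular interior boundary has mean curvature $\lambda=h_\mu(A)$, and that*
$$P(F)\ge I(|F\setminus E|)\qquad\text{for all regions }F\supset E. \tag{2.8}$$
*Then $m\ge\mu$.*

*Proof.* First, $E$ contains a neighborhood of $\partial M$. Indeed, on a thin collar $C$ the distance to $\partial M$ has Laplacian at most $\lambda/2$. The divergence theorem on $C\setminus E$ gives
$$P(E\cup C)\le A+\tfrac\lambda2|C\setminus E|.$$
Since $I'(0)=\lambda$, (2.8) forces $|C\setminus E|=0$ when $C$ is thin enough.

Suppose now that $\partial E$ is smooth, as it always is for $n\le7$. Let $D=M\setminus E$. For bounded $F\subset D$ we have $P(E\cup F)=A+P(F;D)-\sigma(F)$. So (2.8) gives (2.4) with $\theta=1$. Lemma 2 with $\alpha=N_0$ gives (2.1) with $b=b_{N_0}$. By Lemma 1 and (2.3),
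$$\kappa m\ge\frac k{1-N_0}-\frac{kN_0}{1-N_0}=\kappa\mu .$$
The singular case is proved in Section 4. ∎

## 3. Proof of Theorem A

**Lemma 4.** *The function $W$ is right-continuous on $[a_*,\infty)$, and*
$$W(a)=\max\{|E|+V_0(a-P(E)):P(E)\le a\}.$$

*Proof.* Adding a distant coordinate ball to $E$ shows that $W(a)\ge|E|+V_0(a-P(E))$.

Conversely, take regions with $\limsup P(E_j)\le a$ and $|E_j|\to W(a+)$. A subsequence converges in $L^1_{\rm loc}$ to a region $E$. By the coarea formula we can cut $E_j$ along coordinate spheres, with radii tending slowly to infinity, so that the cuts have area $o(1)$ and the inner parts converge to $E$ in $L^1$.

By lower semicontinuity, the outer parts have perimeter at most $a-P(E)+o(1)$. They satisfy the Euclidean isoperimetric inequality up to a factor $1+o(1)$. Hence
$$W(a+)\le|E|+V_0(a-P(E))\le W(a).\qquad∎$$

**Step 1: Schwarzschild ends.** Assume that $g$ is exactly Schwarzschild, of mass $m>0$, outside a compact set $K$ bounded by a symmetric sphere. For any region $E$, the set $E\cup K$ corresponds to a region in Schwarzschild with perimeter at most $P(E)+C$ and volume at least $|E|-C$. By (F2), $W(a)\le V_m(a+C)+C$. So by (1.1),
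$$W(a)-V_\mu(a)\to-\infty\quad\text{as }a\to\infty,\qquad\text{for every }\mu>m.$$

Fix $\mu>m$ and $a_0\ge a_*$ with $a_0>a_\mu$. The function $W$ is nondecreasing and right-continuous, hence upper semicontinuous. So $W-V_\mu$ attains its maximum over $[a_0,\infty)$ at some point $A$.

*Claim: $A=a_0$ and $a_0>a_*$.*

Suppose instead that $A>a_0$ or $A=a_0=a_*$. By Lemma 4, $W(A)=|E|+V_0(p)$ for some region $E$, where $p=A-P(E)\ge0$.

We show that $p=0$. This is clear if $A=a_*$. If $A>a_0$ and $p>0$, then $W(A-t)\ge|E|+V_0(p-t)$ for small $t>0$. Maximality then gives $V_\mu'(A)\le V_0'(p)$. This is impossible, since
$$V_0'(p)=\frac{r(p)}{n-1}\le\frac{r(A)}{n-1}<V_\mu'(A).$$

Thus $P(E)=A$, $|E|=W(A)$, and
$$|F|-V_\mu(P(F))\le|E|-V_\mu(A)\qquad\text{whenever }P(F)\ge a_0. \tag{3.1}$$
If $F\supset E$ has larger volume, then $P(F)>A$. So (3.1) gives (2.8).

Inequality (3.1) also applies whenever $|F\triangle E|$ is small. This is automatic if $a_0=a_*$, and follows from lower semicontinuity of $P$ if $A>a_0$. For such $F$,
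$$P(F)-P(E)\ge h_\mu(A)\,(|F|-|E|)-C(|F|-|E|)^2 .$$
Hence $E$ is almost minimizing, and its interior boundary has mean curvature $h_\mu(A)$. Proposition 3 gives $m\ge\mu$, a contradiction. The claim is proved.

If $a_*>a_m$, we could choose $\mu>m$ with $a_\mu<a_*$ and take $a_0=a_*$, contradicting the claim. So $a_*\le a_m$. For $a_m<a<a'$, apply the claim with $a_0=a$ and let $\mu\downarrow m$. This gives
$$W(a')-W(a)\le V_m(a')-V_m(a). \tag{3.2}$$

**Step 2: general ends.** As in [Br1], the metrics in (F3) can be taken exactly Schwarzschild near infinity, with positive mass. To see this, let $U=1+\frac m2|x|^{2-n}+O(|x|^{1-n})$ be the harmonic conformal factor and let $\varepsilon>0$. Choose $R$ so that $U<1+\frac{m+\varepsilon}2|x|^{2-n}$ for $|x|\ge R$. For small $\eta>0$, the function
$$U_1=1-\eta+\tfrac{m+\varepsilon}2|x|^{2-n}$$
exceeds $U$ near $|x|=R$ and is less than $U$ near infinity.

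On $\{|x|\ge R\}$, replace $U$ by $\min(U,U_1)$ mollified with a small radial kernel. This function is superharmonic and uniformly close to $U$. It equals $U$ near $|x|=R$ and $U_1$ near infinity. The new metric is admissible and has a Schwarzschild end of mass $(1-\eta)(m+\varepsilon)$.

Let $g_j$ be such approximations. Their areas and volumes agree with those of $g$ up to factors $\vartheta_j\downarrow1$. Thus
$$a_*\le\vartheta_ja_{m_j},\qquad W(a')\le\vartheta_jW_j(\vartheta_ja'),\qquad W_j(a/\vartheta_j)\le\vartheta_jW(a).$$
So $a_*\le a_m$ and (3.2) pass to the limit. Right-continuity extends (3.2) to $a=a_m$. ∎

## 4. Singular boundaries

We now finish the proof of Proposition 3. This section is needed only for $n\ge8$. We begin with a version of Gromov's mean-convex smoothing [Gr], which is also used in [BZ].

**Lemma 5.** *Let $E$ be a nonempty compact set containing a neighborhood of $\partial M$. Let $d=\operatorname{dist}(\cdot,E)$, and let $q$ be continuous. Suppose that whenever $y\in E$ is nearest to a point outside $E$, some smooth domain contained in $E$ has $y$ on its boundary, with mean curvature at most $q(y)$ there.*

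*Then for $0<\eta<1/10$ and all small $\delta>0$ there is a smooth domain $\Omega$ with $\{d\le\eta\delta\}\subset\Omega\subset\{d<\delta\}$ such that*
$$H_{\partial\Omega}\le q+\eta,\qquad P(\Omega)\le\frac{1+2\eta}{(1-5\eta)\,\delta}\,\big|\{0<d\le\delta\}\big| .$$
*Near any point where $E$ is a $C^1$ domain, $\partial\Omega\to\partial E$ in $C^1$ as $\eta,\delta\to0$.*

*Proof.* Let $K=\{\eta\delta\le d\le\delta\}$. Take $x\in K$ and a nearest point $y\in E$. Bend the boundary of the given domain slightly inward, keeping it tangent at $y$. For small $\delta$, the point $x$ is then not a focal point. So the normal exponential map defines a smooth distance function $f_x$ near $x$, with $f_x\ge d$ and $f_x(x)=d(x)$. By the Riccati equation, its level set through $x$ has mean curvature at most $q(y)+\eta/2+C\delta<q(x)+\eta$.

Add $\operatorname{dist}(\cdot,x)^4$ to $f_x$ and patch it to a large constant. Then $f_x$ is smooth on $M$, and $f_x>d$ on $K\setminus\{x\}$. Choose a neighborhood $O_x\subset B_\delta(x)$ on which:

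- the level sets of $f_x$ have mean curvature less than $q+\eta$;
- $\nabla f_x$ is within $\eta$ of the parallel transport of the unit vector $\nabla f_x(x)$.

Subtract from $f_x$ a constant in $(0,\eta\delta)$, so small that $K\cap\{f_x\le d\}\subset O_x$. Finitely many of the sets $\{f_x<d\}$ cover $K$. Call the corresponding functions $f_i$. Then $f=\min f_i$ satisfies $d-\eta\delta<f<d$ on $K$.

These properties survive adding small constants to the $f_i$. By the theorems of Sard and Fubini, we may therefore assume that for almost every $t$, the point $(t,t)$ is a regular value of each pair $(f_i,f_j)$ with $i\ne j$. Let $T\subset[2\eta\delta,\delta-2\eta\delta]$ be a compact set of such $t$, of measure at least $(1-5\eta)\delta$.

Put $f^s=-s^{-1}\log\sum_ie^{-sf_i}$ and $p_i=e^{-sf_i}/\sum_je^{-sf_j}$. Then $f^s\to f$ uniformly as $s\to\infty$, and $\nabla f^s=\sum p_i\nabla f_i$. Where this gradient is nonzero, let $\Pi$ be its orthogonal complement. The mean curvature of the level set satisfies
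$$|\nabla f^s|\,H=\sum p_i\operatorname{tr}_\Pi\nabla^2f_i-s\sum p_i\big|df_i|_\Pi\big|^2. \tag{4.1}$$

We claim that for large $s$, $H<q+\eta$ at all such points of $K$ with $f^s\in T$. Otherwise take offending points with $s\to\infty$, and pass to limits $z$, $p_i^*$ and $\Pi^*$. If $p_i^*>0$, then $f_i(z)=f(z)\in T$. The left side of (4.1) is bounded below, so $df_i|_{\Pi^*}=0$ for each such $i$. By pairwise transversality there is only one such $i$. Then (4.1) bounds $\limsup H$ by the mean curvature of the level set of $f_i$ at $z$. This is less than $q(z)+\eta$, a contradiction.

The weights $p_i$ tend to zero uniformly where $f_i\ge d$. So $|\nabla f^s|\le1+2\eta$ on $K$ for large $s$. The coarea formula gives a regular value $t\in T$ whose level set in $K$ obeys the stated area bound. Take $\Omega=\{d<\eta\delta\}\cup(K\cap\{f^s\le t\})$.

Finally, consider a chart in which $E$ is a $C^1$ subgraph. On $K$, both $\nabla d$ (where it exists) and $\nabla f^s$ are within $o(1)$ of the normal of $\partial E$ at nearby points. So each vertical line meets $K$ in an interval and meets $\partial\Omega$ once. The resulting graphs converge in $C^1$. ∎

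Smoothing $E$ directly could destroy (2.4) for small sets. We therefore first move the singularities into a part of the boundary with negative mean curvature.

*End of the proof of Proposition 3.* Fix $\alpha$ slightly larger than $N_0$, so that $c\beta_\alpha>\lambda$. Fix $\theta<1$ with $c\theta^2\beta_\alpha>\lambda$. Let $\varepsilon\in(0,1)$ be small.

**Step 1: a new domain.** By (F4), nearest points on $\partial E$ are regular. The Riccati equation therefore gives $|\{0<d\le\delta\}|\le(1+o(1))\delta A$. Lemma 5 yields a smooth $\Omega\supset E$ with $H\le\lambda+\varepsilon$ and $P(\Omega)\le A+\varepsilon$.

Let $E'$ minimize $P(F)+\varepsilon|F|$ among regions containing $\Omega$. Then $A\le P(E')\le A+\varepsilon$. The region $E'$ is almost minimizing, because smoothness of $\Omega$ gives $P(F\cup\Omega)\le P(F)+C|\Omega\setminus F|$. By (F4), the contact set $\partial E'\cap\partial\Omega$ consists of regular points. At all other regular points, $H=-\varepsilon$.

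We verify (2.4) for $D=M\setminus E'$. Let $F\subset D$ be bounded, with $v=|F|$ and $p=P(F;D)<\infty$. Let $s\ge\sigma(F)$ be the area of $\partial D$ covered by $F$. Then
$$p-s\ge I(v)-A-\varepsilon,\qquad p-s\ge-\varepsilon v,\qquad p+s\ge C^{-1}v^{\frac{n-1}n}.$$
These follow from (2.8), the minimality of $E'$, and the isoperimetric inequality of $M$, respectively. The last two give
$$p-\theta s\ge\frac{1-\theta}{2C}\,v^{\frac{n-1}n}-v .$$
The right side is at least $I(v)-A$ for $v\le v_0$, where $v_0>0$ is independent of $\varepsilon$. For $v\ge v_0$, the first inequality gives (2.4) once $\varepsilon\le(1-\theta)(I(v_0)-A)$.

Take $\varepsilon$ so small that also $c\theta^2\beta_\alpha A/(A+\varepsilon)\ge\lambda+3\varepsilon$. Lemma 2 gives $\operatorname{Cap}(D)\ge\theta^2k/(1-N_0)$ and
$$\frac{\lambda+3\varepsilon}c\int_{\partial D}u^2\le\int_D|\nabla u|^2+b_\alpha u_\infty^2. \tag{4.2}$$

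**Step 2: smoothing it.** Choose a continuous $q$ with values in $[-\varepsilon,\lambda+\varepsilon]$, equal to $\lambda+\varepsilon$ on the contact set and to $-\varepsilon$ near the singular set of $\partial E'$. Apply Lemma 5 to $E'$ and $q$, with $\eta,\delta\to0$. Let $D_j\subset D$ be the unbounded components of the complements of the resulting domains. Since $D$ is connected, each compact subset of $D$ eventually lies in $D_j$.

Choose a continuous $\chi$ with values in $[0,1]$, vanishing near the singular set and equal to $1$ on $\{q\ge-\varepsilon/2\}$. For large $j$ we have $H\le(\lambda+2\varepsilon)\chi$ on $\partial D_j$.

We claim that (2.1) holds on $D_j$ with $b=b_\alpha$ for large $j$. Otherwise, along a subsequence, there are $u_j$ with
$$\int_{D_j}|\nabla u_j|^2+b_\alpha(u_j)_\infty^2=1,\qquad(\lambda+2\varepsilon)\int_{\partial D_j}\chi u_j^2>c .$$
By the Sobolev inequality on the end and the Poincaré inequality, a subsequence converges weakly in $H^1_{\rm loc}(D)$ to some $u$ with $\int_D|\nabla u|^2+b_\alpha u_\infty^2\le1$.

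Near $\operatorname{supp}\chi$ the boundaries converge in $C^1$. Flatten them in finitely many charts and use compactness of the trace. This gives $(\lambda+2\varepsilon)\int_{\partial D}\chi u^2\ge c$, which contradicts (4.2).

Since $\operatorname{Cap}(D_j)\ge\operatorname{Cap}(D)$, Lemma 1 gives
$$\kappa m\ge\frac{\theta^2k}{1-N_0}-b_\alpha.$$
Let $\theta\uparrow1$ and then $\alpha\downarrow N_0$. By (2.3), $m\ge\mu$. ∎

## 5. Proofs of the corollaries

### Corollary B

Let $A=P(E)$. If $A\le a_m$, the inequality is trivial, so assume $A>a_m$. Pushing $E$ outward near a regular interior boundary point gives regions of volume $|E|+t$ and perimeter $A+Ht+o(t)$. So for any $h>\max(H,0)$ and small $t>0$, Theorem A gives
$$t\le W(A+ht)-W(A)\le \frac{ht}{h_m(A)}+o(t).$$
Hence $H\ge h_m(A)$, which gives the stated inequality.

Suppose that $n\le7$ and that equality holds with $m,H>0$. Then $A>a_m$, and Theorem A gives (2.8) with $\mu=m$. Isoperimetric regions are almost minimizing. So the proof of Proposition 3 applies, with equality at every step.

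The function $\psi$ of Lemma 1 satisfies $\psi>1$, since $\partial_\nu\psi<0$. Apply the proof of (2.5) to $u=\psi$. Because $\Psi$ is strictly decreasing, equality in (2.7) forces $\sigma(F_t)=A$ for almost every $t\in(1,\sup\psi)$. So $\psi$ is constant on $\partial E$.

By (F1), $\tilde g=\psi^{4/(n-2)}g$ is Schwarzschild. The function $1/\psi$ is $\tilde g$-harmonic and constant on the horizon, hence radial. Thus $g$ is rotationally symmetric and scalar-flat outside $E$, so it is Schwarzschild there. ∎

### Corollary C

Inequalities (1.2) and (1.1) give $m_{\rm iso}\le m$.

For the converse we recall the computation of [FST]. Let $B_t$ be the region inside $S_t=\{|x|=t\}$, and let $e=g-\delta$. Using Euclidean quantities, put $T(t)=\int_{S_t}\operatorname{tr}_{S_t}e$ and $Y(t)=\int_{S_t}e(\nu,\nu)$. Then
$$P(B_t)=\omega t^{n-1}+\tfrac12T+O(t^{n-1-2\tau}),\qquad \tfrac d{dt}|B_t|=\omega t^{n-1}+\tfrac12(T+Y)+O(t^{n-1-2\tau}).$$
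By the divergence theorem on $S_t$, the definition of the mass reads
$$(n-1)Y+(n-2)T-tT'=2(n-1)\omega\,(m+o(1))\,t .$$
The left side is $2(n-1)$ times the derivative of $\frac12\int^t(T+Y)-\frac{tT}{2(n-1)}$. Since $2\tau>n-2$, it follows that
$$|B_t|-V_0(P(B_t))=\tfrac12\omega\,(m+o(1))\,t^2. \tag{5.1}$$
So $m_{\rm iso}=m$.

Now write $v=\omega s^n/n$, and consider any function of the form
$$J(v)=\omega s^{n-1}\Big(1-\tfrac{n-1}2(m+o(1))\,s^{2-n}\Big)\qquad(s\to\infty). \tag{5.2}$$
Put $C_J(v)=\big(\int_v^\infty J^{-p/(p-1)}\big)^{1-p}$. Since $\frac{p(n-1)}{p-1}=\gamma+n$,
$$\int_v^\infty J^{-\frac p{p-1}}=\omega^{-\frac1{p-1}}\Big(\frac{s^{-\gamma}}\gamma+\frac{(\gamma+n)(m+o(1))}{2(\gamma+n-2)}\,s^{2-n-\gamma}\Big).$$
So $C_J(v)$ is the $p$-capacity of a Euclidean ball of radius
$$s-\frac{\gamma+n}{2(\gamma+n-2)}\,(m+o(1))\,s^{3-n}. \tag{5.3}$$

By (1.2), all large regions satisfy $P(F)\ge J(|F|)$ for one such $J$. The coarea formula and Hölder's inequality then give $\operatorname{Cap}_p(K)\ge C_J(|K|)$. By (5.3), $m_p\le m$.

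By (5.1), the function defined by $J(|B_t|)=P(B_t)$ also has the form (5.2). Since $|\nabla|x||=1+O(t^{-\tau})$ on $S_t$, the first-order terms cancel in
$$\int_{S_t}|\nabla|x||^{p-1}=\big(1+O(t^{-2\tau})\big)\,P(B_t)^p\Big(\frac d{dt}|B_t|\Big)^{1-p}.$$
Testing with functions of $|x|$ gives $\operatorname{Cap}_p(B_t)\le(1+o(t^{2-n}))\,C_J(|B_t|)$. Hence $m_p\ge m$. ∎

### Corollary D

We first localize Theorem A. In an admissible manifold, let $Z$ be a maximizer in Lemma 4 for $a=a_m$. For a compact smooth domain $F\subset\operatorname{int}M$ we have $P(Z\cup F)\le P(Z)+|\partial F|$. So Lemma 4 gives $W(a_m+|\partial F|)\ge W(a_m)+|F\setminus Z|$. By Theorem A,
$$P(Z)\le a_m,\qquad |F\setminus Z|\le V_m(a_m+|\partial F|). \tag{5.4}$$

**Lemma 6.** *There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $M$ be horizon-free, and let $B_{4s}\subset\operatorname{int}M$ be a coordinate ball on which $\frac12\delta\le g\le2\delta$. Then every region $Z$ with $P(Z)\le\varepsilon s^{n-1}$ satisfies $|B_{4s}\setminus Z|\ge\varepsilon s^n$.*

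*Proof.* Suppose not. Then $P(Z\cup B_t)\le C\varepsilon s^{n-1}$ for some $t\in(3s,4s)$. Let $E$ minimize $P$ among regions containing $B_s$, and put $u(t)=|B_t\setminus E|$. The relative isoperimetric inequality in $B_{3s}$ gives $u(3s)\le C\varepsilon s^n$. Comparing $E$ with $E\cup B_t$ gives $u^{(n-1)/n}\le Cu'$. For small $\varepsilon$, these two facts force $u(2s)=0$.

So $\partial E$ avoids the obstacle $B_s$ and is locally area-minimizing in $\operatorname{int}M$. It is bounded by (F4). By the strong maximum principle, it coincides with $\partial M$ near any point where the two meet. Hence $\partial E\cap\operatorname{int}M$ is a nonempty compact minimal hypersurface, a contradiction. ∎

Now let $X$ be a local limit of horizon-free manifolds with $m_i\to\bar m<\infty$. A subsequence of the sets $Z_i$ from (5.4) converges in $L^1_{\rm loc}(X)$ to a set $Z$ of perimeter at most $a_{\bar m}$. By passing to the limit and approximating $F$ by smooth domains,
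$$|F\setminus Z|\le V_{\bar m}(a_{\bar m}+|\partial F|)\qquad\text{for all }F\Subset X\text{ of finite perimeter}. \tag{5.5}$$

*Part 1.* We may assume that $m_i\to\bar m<\infty$, and we apply the above to the end. Fix a large $R$. Since $Z$ has finite perimeter, either $Z$ or its complement has finite volume in $\{|x|>R\}$.

In the second case, choose $s$ with $a_{\bar m}<\varepsilon s^{n-1}$, and a distant ball with $|B_{4s}\setminus Z|<\varepsilon s^n$. This contradicts Lemma 6 in $M_i$ for large $i$.

So $Z\cap\{|x|>R\}$ has finite volume. For a compact region $K$, apply (5.5) to $K\cap\{|x|>R\}$. This gives $|K|\le V_{\bar m}(P(K)+C)+C$, with $C$ independent of $K$. By (1.1), $m_{\rm iso}(X,\bar g)\le\bar m$. The statement about the ADM mass follows from Corollary C.

*Part 2.* Suppose that a connected manifold $X$ embeds isometrically in horizon-free manifolds with $m_i\to0$. Then $X$ has nonnegative scalar curvature and is a local limit with $\bar m=0$. The set $Z$ has zero perimeter, so up to a null set it is empty or all of $X$. Lemma 6 excludes the second case.

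By (5.5), $X$ satisfies the Euclidean isoperimetric inequality $|F|\le V_0(|\partial F|)$. By Cheng's theorem [Ch, Theorem 1.1], an open set with nonnegative scalar curvature that satisfies this inequality for small volumes is flat. ∎
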